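\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\title{Exceptional Rank One Orbit Closures in Genus Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The strata $\cH(2,1,1,1,1)$ and $\cH(2,2,2,2)$ contain three-dimensional $\GL$ orbit closures that are neither eigenform loci nor loci of branched covers. They are built from the symmetries of the decagon and of the icosahedron.
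\end{abstract}

\maketitle

\section{Introduction}

The group $\GL$ acts on each stratum of holomorphic one-forms. Its orbit closures are linear in period coordinates by Eskin--Mirzakhani~\cite{EM} and Eskin--Mirzakhani--Mohammadi~\cite{EMM}. Among those of rank one, the standard examples besides closed orbits and loci of covers are the genus two eigenform loci of Calta~\cite{Ca} and McMullen~\cite{Mc1}, and McMullen's Prym eigenform loci in genus three, four and five~\cite{Mc2}. There are no others in genus two by McMullen~\cite{Mc3}, nor in $\cH^{odd}(2,2)$ or $\cH(3,1)$ by Ygouf~\cite{Yg}. We show that this list is incomplete in genus four and in genus five.

Write $\varphi=(1+\sqrt5)/2$, and call a translation surface primitive if it is not a translation cover of a surface of lower genus.

\begin{thm}\label{T:main}
There are orbit closures $\M_{\mathrm{dec}}\subset\cH(2,1,1,1,1)$ and $\M_{\mathrm{ico}}\subset\cH(2,2,2,2)$ with the following properties.
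\begin{enumerate}
\item Each has dimension three, rank one, and field of definition $\Q(\sqrt5)$.
\item The rel deformation of $\M_{\mathrm{dec}}$ fixes the double zero and moves the simple zeros with velocities $\pm1,\pm\varphi$. That of $\M_{\mathrm{ico}}$ moves the zeros with velocities $\pm1,\pm\varphi^3$.
\item Almost every surface in each is primitive.
\item Each is a hypersurface in a four-dimensional Prym eigenform locus of its stratum.
\end{enumerate}
\end{thm}

In particular, in both genera there are primitive Prym eigenforms whose orbits are neither closed nor dense in a component of the eigenform locus. Irrational velocities are known to occur for the golden marked points in genus two (see Apisa~\cite{Ap}), and so for covers branched over them. In Theorem~\ref{T:main} they occur for the zeros of primitive surfaces. We do not classify all orbit closures in these strata, and we do not prove that the two examples are unique.

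The proof uses Galois covers of the sphere whose group is a reflection group. The idea of forcing all zeros of a form into a ramified fiber, and then comparing the dimension of the family with that of its space of periods, comes from the rank two dihedral examples of McMullen--Mukamel--Wright~\cite{MMW} and Eskin--McMullen--Mukamel--Wright~\cite{EMMW}. Lam~\cite{La} found rank two examples for the groups $F_4$ and $H_3$, and the degree twelve icosahedral covers below are modeled on his. In those constructions the monodromy of the distinguished fiber fixes no nonzero vector. Here it fixes a line. This line becomes the rel deformation, and the velocities in Theorem~\ref{T:main} are the heights of the vertices of the decagon and the icosahedron along it. To show that the required covers exist we smooth a nodal one, using the dimension argument of Eisenbud and Harris~\cite{EH}.

\section{Background}\label{S:background}

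If $\Sigma$ is the set of zeros of $\omega$, then period coordinates near $(X,\omega)$ take values in $H^1(X,\Sigma;\C)$. Let $p$ be the projection to $H^1(X;\C)$. Its kernel is the space of functions on $\Sigma$ modulo constants, and the values of such a function are the velocities of the zeros.

\begin{defn}
Let $T$ be a tangent space of an orbit closure. The rank is $\frac12\dim p(T)$, and the rel deformations are the elements of $T\cap\ker p$. The field of definition is the smallest field over which $T$ is defined~\cite{Wr}.
\end{defn}

The following criterion is a variant of one in~\cite{MMW}.

\begin{lemma}\label{L:linear}
Let $\M$ be an irreducible closed subvariety of a stratum, of dimension $d$. Suppose that in some period chart $\M$ contains a nonempty open subset of a $d$-dimensional subspace defined over $\R$. Then $\M$ is an orbit closure.
\end{lemma}

\begin{proof}
The regular locus of $\M$ is connected, so by analytic continuation it is everywhere locally a subspace defined over $\R$. The same then holds for each local branch of $\M$ at a singular point. Hence for $x\in\M$ the set of $g\in\GL$ with $gx\in\M$ is open and closed, and $\M$ is invariant. By~\cite{EMM} there are only countably many orbit closures, and those properly contained in $\M$ have smaller dimension. So some orbit is dense in $\M$.
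\end{proof}

Let $G\subset O(V)$ be a finite group acting irreducibly on a Euclidean space $V$ of dimension at least two. Let $Z\to\bP^1$ be a connected $G$-cover with monodromy $(g_1,\dots,g_r)$. An \emph{equivariant form} is a $V\otimes\C$-valued one-form $\Omega$ on $Z$ with $g^*\Omega=g\Omega$ for all $g\in G$. The Chevalley--Weil formula gives
\begin{equation}\label{E:CW}
\dim\,(H^1(Z;\R)\otimes V)^G=\sum_{i=1}^r\operatorname{codim}V^{g_i}-2\dim V,
\end{equation}
and the holomorphic equivariant forms make up a complex space of half this dimension.

Suppose that $g$ is the local monodromy at $z\in Z$, of order $m$. Choose a coordinate $t$ at $z$ with $g^*t=e^{2\pi i/m}t$. Then
\begin{equation}\label{E:expansion}
\Omega=\sum_a v_a\,t^a\,\frac{dt}{t}\qquad\text{with}\qquad gv_a=e^{2\pi ia/m}v_a.
\end{equation}
We call those $a$ with $v_a\neq0$ the \emph{exponents} of $\Omega$ at $z$.

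Fix a nonzero vector $e\in V$, with orbit $O$ and stabilizer $H$. The form $\langle\Omega,e\rangle$ descends to a form $\omega$ on $X=Z/H$. Since $O$ spans $V$, the form $\omega$ is nonzero whenever $\Omega$ is. The map $X\to\bP^1$ has degree $|O|$, and its points over the image of $z$ correspond to the cycles of $g$ on $O$. Near the point given by a cycle of length $n$ through $e'\in O$, the function $t^{m/n}$ is a coordinate on $X$ and $\omega$ is given by $\langle\Omega,e'\rangle$.

We also use admissible $G$-covers of stable $r$-pointed curves of genus zero. By Abramovich--Corti--Vistoli~\cite{ACV}, such a cover has a universal deformation $\cZ\to B$ over a polydisc of dimension $r-3$. Each node of the base curve has a coordinate $\epsilon$ on $B$, and $\cZ$ has the equation $tt'=\epsilon$ near the nodes above it. The other coordinates on $B$ are the moduli of the components of the base curve.

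\begin{lemma}\label{L:det}
Let $\cL$ be a $G$-equivariant line bundle on $\cZ$, and suppose that
\[\chi=\dim H^0(\cZ_\beta,\cL\otimes V)^G-\dim H^1(\cZ_\beta,\cL\otimes V)^G,\]
which does not depend on $\beta\in B$, is at most zero. Then the set of $\beta$ with $H^0(\cZ_\beta,\cL\otimes V)^G\ne0$ is analytic, and each of its components has codimension at most $1-\chi$.
\end{lemma}

\begin{proof}
Locally on $B$, the two spaces are the kernel and the cokernel of a map of vector bundles $E^0\to E^1$. The locus where this map is not injective has codimension at most $\operatorname{rank}E^1-\operatorname{rank}E^0+1$ at each of its points.
\end{proof}

\section{Decagonal and Icosahedral Covers}\label{S:covers}

The next assumption holds for the rest of the paper.

\begin{ass}\label{A:main}
We are in one of two cases.

\emph{Decagonal case.} $O\subset V=\R^2$ is the vertex set of a regular decagon and $G$ is its symmetry group, of order $20$. A reflection is a \emph{vertex reflection} or an \emph{edge reflection} according to whether its mirror contains a vertex. The element $c$ is an edge reflection. We study connected covers with monodromy $(c,r_1,\dots,r_5)$, where four of the $r_i$ are vertex reflections and one is an edge reflection.

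\emph{Icosahedral case.} $O\subset V=\R^3$ consists of the twelve cyclic permutations of $(0,\pm1,\pm\varphi)$ and $G=A_5\times\{\pm I\}$ is its symmetry group. The element $c$ is a rotation of order three. We study connected covers with monodromy $(c,r_1,\dots,r_6)$, where the $r_i$ are reflections.

In both cases $\ell\in\{2,3\}$ is the order of $c$, so the covers have $\ell+1$ moduli. The fibers of $Z$ and $X$ over the branch point of $c$ are denoted $D$ and $\Sigma$.
\end{ass}

Genera of curves $Z/H$ will be computed from the Riemann--Hurwitz formula and the following cycle types on $O$.
\[
\begin{array}{ll|ll}
\multicolumn{2}{c|}{\text{decagon}}&\multicolumn{2}{c}{\text{icosahedron}}\\ \hline
\text{vertex reflection}&1^2\,2^4&\text{reflection}&1^4\,2^4\\
\text{edge reflection}&2^5&\text{half turn}&2^6\\
\text{element of order ten}&10&\text{element of order ten}&2\cdot10\\
&&\text{rotation of order three}&3^4
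\end{array}
\]
For the covers in Assumption~\ref{A:main}, $X$ has genus four in the decagonal case and five in the icosahedral case. The right side of~\eqref{E:CW} equals two, so $Z$ carries a nonzero holomorphic equivariant form $\Omega$, unique up to scale.

\begin{defn}
A cover as in Assumption~\ref{A:main} is \emph{special} if $\Omega$ vanishes to order at least $\ell-1$ along $D$. The special covers form a closed subvariety $\cS$ of the Hurwitz space.
\end{defn}

\begin{lemma}\label{L:zeros}
Take any connected $G$-cover with a branch point of monodromy $c$, and a nonzero meromorphic equivariant form that vanishes to order at least $\ell-1$ above that point. Then the orders of $\omega$ above that point are at least $(2,1,1,1,1)$ in the decagonal case and $(2,2,2,2)$ in the icosahedral case. For a special cover these are the exact orders, and $\omega$ has no other zeros.
\end{lemma}

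\begin{proof}
All cycles of $c$ on $O$ have length $\ell$. So $t$ is a coordinate at each of the $|O|/\ell$ points of the fiber of $X$, and $\omega$ has order at least $\ell-1$ at each. In the decagonal case there is a vertex $e'$ perpendicular to the mirror of $c$. By~\eqref{E:expansion}, $\langle v_a,e'\rangle=0$ for even $a$. Hence $\omega$ has even order, and so order at least two, at the point given by the cycle $\{\pm e'\}$. For a special cover these lower bounds already add up to the degree of the canonical divisor of $X$.
\end{proof}

\begin{lemma}\label{L:periods}
For a special cover, the class of $\omega$ lies in $T\otimes\C$, where $T\subset H^1(X,\Sigma;\R)$ is a three-dimensional subspace that is locally constant over the Hurwitz space and defined over $\Q(\sqrt5)$. Moreover $\dim p(T)=2$, and $T\cap\ker p$ is spanned by the velocities in Theorem~\ref{T:main}(2).
\end{lemma}

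\begin{proof}
Let $\widetilde T=(H^1(Z,D;\R)\otimes V)^G$, whose complexification contains the class of $\Omega$. Since $V^G=0$, the long exact sequence of the pair $(Z,D)$ gives
\[0\to(H^0(D;\R)\otimes V)^G\to\widetilde T\to(H^1(Z;\R)\otimes V)^G\to0.\]
The first term is isomorphic to the line $V^c$, and the last has dimension two. Pairing with $e$ maps $\widetilde T$ to $H^1(Z,D;\R)^H=H^1(X,\Sigma;\R)$. This map and its analogue in absolute cohomology are injective because $O$ spans $V$. Let $T$ be the image. It is defined over $\Q(\sqrt5)$ since, after scaling, all inner products of vectors in $O$ lie in this field.

If $n$ spans $V^c$, then $T\cap\ker p$ is spanned by the function on $\Sigma$ whose value on the cycle through $e'$ is $\langle n,e'\rangle$. For the decagon these values are proportional to $0,\pm\cos54^\circ,\pm\cos18^\circ$. The value $0$ is taken at the double zero, and $\cos18^\circ=\varphi\cos54^\circ$. For the icosahedron we may take $n=(1,1,1)$. The values are then $\pm(\varphi-1)$ and $\pm(\varphi+1)$, and $\varphi+1=\varphi^3(\varphi-1)$.
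\end{proof}

\section{Existence of Special Covers}\label{S:existence}

Being special is $\ell-1$ conditions on $\ell+1$ moduli. This count shows neither that $\cS$ is nonempty nor that $X$ varies along it. Both facts are contained in the following proposition.

\begin{prop}\label{P:existence}
The pointed curves $(X,\Sigma)$ given by special covers form a subset of dimension at least two of the moduli space of pointed curves.
\end{prop}

\begin{proof}
Let $N$ be the symmetry group of the decagon, acting on the plane $V'$. In the decagonal case $N=G$ and $V'=V$.

In the icosahedral case we identify $N$ with the stabilizer in $G$ of the axis through a pair of opposite vertices. The plane $V'$ is perpendicular to this axis, and the decagon is the projection of the other ten vertices. Vertex reflections of $N$ are reflections of $V$ that fix the axis pointwise. Edge reflections of $N$ are half turns of $V$ that reverse the axis. Elements of order ten also reverse it.

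\step{Step 1: A curve of $N$-covers}

For $s\in\C$ with $s\ne0$ and $s^3\neq27$, let $Y_s$ be the smooth projective model of
\[(w^5+w^{-5})^2=x(x-s)^2.\]
It is the pullback of the cover $w\mapsto(w^5+w^{-5})^2$ by a cubic polynomial. So it is an $N$-cover of the $x$-line, where $w\mapsto e^{2\pi i/10}w$ is rotation by $36^\circ$ and $\iota:w\mapsto w^{-1}$ is the vertex reflection that fixes $(1,0)$. The local monodromy is a vertex reflection at each of the three roots of $x(x-s)^2=4$, an edge reflection $b$ at $x=0$, and a rotation $h$ by $\pm108^\circ$ at $x=\infty$. These generate $N$, so $Y_s$ is connected. Its genus is ten.

The quotient of $Y_s$ by the rotations is an elliptic curve, with holomorphic form
\[\theta=\frac{(x-s)\,dx}{w^{10}-w^{-10}}=\frac{dx}{\sqrt{x\,(x(x-s)^2-4)}}.\]
Since $\iota^*\theta=-\theta$, the form
\[\Omega_s=\Big(\frac{w-w^{-1}}{2i},\,-\frac{w+w^{-1}}2\Big)\,\theta\]
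is $N$-equivariant. At the two points over $x=\infty$, the order of $\theta$ is $9$ and that of $w$ is $\pm3$. Thus $\Omega_s$ is holomorphic and vanishes to order six at these points.

Put $y=w+w^{-1}$ and $\xi=(w^5+w^{-5})/(x-s)$, so that $\xi^2=x$. The genus four curve $X_s=Y_s/\iota$ is
\[y^5-5y^3+5y=\xi^3-s\xi.\]
Its point $\infty$ is the only pole of $y$, and the pole has order three. By Clifford's theorem, $(X_s,\infty)$ determines $y$ up to an affine map. The finite branch values of $y$ are the roots of $27(y^5-5y^3+5y)^2=4s^3$, and they converge in pairs to five distinct points as $s\to0$. So the moduli of $(X_s,\infty)$ vary with $s$.

The $N$-covers $Y$ with these five types of local monodromy have two moduli. We claim that only a one-dimensional set of them carry a nonzero holomorphic equivariant form with values in $V'\otimes\C$ that vanishes to order at least six at the points $P,P'$ fixed by $h$.

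Let $\omega_\pm$ be the components of such a form along the eigenlines of the rotations. By~\eqref{E:expansion}, their exponents at $P$ are congruent to $7$ and $3$ modulo $10$, in some order. So we may assume that $\omega_+$ and $\omega_-$ have orders at least $6$ and $12$ at $P$. A reflection exchanges $P$ with $P'$ and, up to scale, $\omega_+$ with $\omega_-$. Since the canonical divisor has degree $18$, the divisors of $\omega_\pm$ are $6P+12P'$ and $12P+6P'$. The function $(\omega_-/\omega_+)^5$ descends to the elliptic curve $Y/\langle h\rangle$, where its divisor is $3\bar P-3\bar P'$. As $\bar P$ and $\bar P'$ are exchanged by the elliptic involution, there are finitely many choices for the branch point of $h$ once the other four are fixed. This proves the claim.

Fix a general value $s_0$. Near $Y_{s_0}$, the covers in the claim are then exactly the $Y_s$.

\step{Step 2: A nodal cover}

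We can write $h=cr_1$, with $c$ as in Assumption~\ref{A:main} and $r_1$ a reflection. In the decagonal case take two mirrors that meet at $54^\circ$; then $r_1$ is a vertex reflection. In the icosahedral case $-h$ is a rotation by $\pm72^\circ$. It is therefore the product of a rotation $c$ of order three and a half turn $-r_1$. In both cases $c$ and $r_1$ generate $G$. Let $Z^-$ be the connected $G$-cover of a sphere with monodromy $(c,r_1,h^{-1})$. The curve $Z^-/H$ has genus zero.

Attach this sphere to the $x$-line at $\infty$, and glue $Z^-$ to the induced $G$-cover $G\times_NY_{s_0}$.

In the icosahedral case, the half turn $b$ is the product of two commuting reflections $r_5,r_6\in G$. In this case attach a further sphere at $x=0$, carrying the $G$-cover with monodromy $(r_5,r_6,b^{-1})$. Each component of this cover is a sphere with two nodes, which we call a \emph{bridge}.

The result is an admissible $G$-cover. Let $\cZ\to B$ be its universal deformation, so that $\dim B=\ell+1$. The smooth fibers are covers as in Assumption~\ref{A:main}. Let $\epsilon$ be the coordinate of the node at $\infty$ and, in the icosahedral case, let $\epsilon'$ be that of the node at $0$. Let $\Gamma\subset B$ be the curve on which all nodes persist and $Y_{s_0}$ is deformed to $Y_s$. We shrink $B$ as needed.

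\step{Step 3: Extending the condition of being special over $B$}

Let $\cZ^-$ be the divisor swept out by $Z^-$ over $\{\epsilon=0\}$. Near a node $tt'=\epsilon$, where $t'$ is the coordinate on $Z^-$, it is given by $t=0$. Write $K$ for the relative dualizing sheaf, and set
\[\cL=K\big(-(\ell-1)D-6\cZ^-\big),\qquad
\Lambda=\{\beta\in B: H^0(\cZ_\beta,\cL\otimes V)^G\neq0\}.\]
A smooth fiber lies over $\Lambda$ exactly when it is special.

On a smooth fiber, the invariant parts of $H^0$ and $H^1$ of $K\otimes V$ have dimensions one and zero. By~\eqref{E:expansion}, each of the coefficients $v_1,\dots,v_{\ell-1}$ at a point of $D$ lies in a one-dimensional eigenspace of $c$. Thus $\chi=1-(\ell-1)$. By Lemma~\ref{L:det}, \emph{every component of $\Lambda$ has dimension at least two.}

Near a node $tt'=\epsilon$, the bundle $\cL$ is generated by
\[t^6\,\frac{dt}{t}=-\epsilon^6\,(t')^{-6}\,\frac{dt'}{t'}.\]
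So when $\epsilon=0$, an invariant section of $\cL\otimes V$ on the fiber is a pair of equivariant forms: a form $\Omega^-$ on $Z^-$ and a form $\Omega^+$ on the rest of the fiber. At these nodes the exponents of $\Omega^-$ are at least $-6$, those of $\Omega^+$ are at least $6$, and the two extreme coefficients must match. In addition, $\Omega^-$ vanishes to order at least $\ell-1$ along $D$.

The eigenvalues of $h$ allow only exponents congruent to $\pm3$ modulo $10$ in the decagonal case, and to $\pm3$ or $5$ in the icosahedral case. So the matching condition is vacuous, and
\begin{equation}\label{E:exponents}
\begin{gathered}
\text{the exponents of $\Omega^+$ are at least $7$,}\\
\text{those of $\Omega^-$ are at least $-3$ (decagon) or $-5$ (icosahedron).}
\end{gathered}
\end{equation}
Extend $\Omega_s$ equivariantly to $G\times_NY_s$, and by zero to the other components. This gives a nonzero invariant section, so $\Gamma\subset\Lambda$.

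\step{Step 4: The only singular fibers over $\Lambda$ are those over $\Gamma$}

Take an invariant section of $\cL\otimes V$ on a singular fiber.

Suppose that $\epsilon=0$ and $\Omega^-\neq0$, and consider the form that $\Omega^-$ induces on the sphere $Z^-/H$. In the decagonal case, by~\eqref{E:exponents}, its only pole has order at most four, so it has at most two zeros. In the icosahedral case it has a pole of order at most six at the $10$-cycle of $h$ and one of order at most two at the $2$-cycle, so it has at most six zeros. Lemma~\ref{L:zeros} requires six and eight zeros respectively. Hence $\Omega^-=0$ whenever $\epsilon=0$. In the decagonal case, Step~1 now finishes the argument.

Consider the icosahedral case. If $\epsilon'=0$, look at the bridge stabilized by $\langle r_5,r_6\rangle$. The residues at its two nodes lie in $V^b\otimes\C$. The reflection $r_5$ exchanges the nodes and fixes $V^b$ pointwise, so the residues are equal. They also sum to zero, so both vanish. Hence the section is zero on every bridge, and it is holomorphic at the points where the bridges are attached. There are three cases.

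\begin{enumerate}
\item $\epsilon\neq0$ and $\epsilon'=0$. The section is a holomorphic equivariant form on a connected $G$-cover whose monodromy consists of $c$, four reflections and $b$. The quotient by $H$ has genus four. If the form were nonzero, then $\omega$ would have at least eight zeros by Lemma~\ref{L:zeros}, which is impossible.

\item $\epsilon=0$ and $\epsilon'\neq0$. The form $\Omega^+$ lives on a $G$-cover whose monodromy consists of $h$ and five reflections. This cover is connected, because $N$ is a maximal subgroup of $G$ and $r_5\notin N$. The quotient by $H$ again has genus four. By~\eqref{E:exponents}, $\omega$ has order at least six at the $10$-cycle of $h$. If $e'$ lies on the axis of $h$, then $\langle v_a,e'\rangle=0$ unless $a\equiv5\pmod{10}$, and so unless $a\geq15$. As $t^5$ is a coordinate at the $2$-cycle, $\omega$ has order at least two there. This makes eight zeros, so $\Omega^+=0$.

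\item $\epsilon=\epsilon'=0$. The section is determined by a holomorphic $N$-equivariant form on an $N$-cover $Y$ near $Y_{s_0}$. Its component along the axis descends to a double cover of the sphere branched only at the points of $h$ and $b$, so this component is zero. The form therefore has values in $V'\otimes\C$. If it is nonzero, then~\eqref{E:exponents} and Step~1 show that the fiber lies over $\Gamma$.
\end{enumerate}

\step{Step 5: The pointed curves vary in two dimensions}

By Steps~3 and~4, every point of $\Gamma$ is a limit of points of $\Lambda$ with smooth fibers, that is, of special covers. Sending $\beta$ to the stable model of $(\cZ_\beta/H,\Sigma)$ gives a continuous map from $B$ to the Deligne--Mumford compactification. Over $\Gamma$ this stable curve is singular: it contains both $X_s$ and the sphere $Z^-/H$, which carries all of $\Sigma$. By Step~1, infinitely many different stable curves occur.

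The pointed curves given by special covers thus form a constructible set whose closure contains infinitely many boundary points. Such a set has dimension at least two.
\end{proof}

\begin{rem}
In the decagonal case, special covers can also be written down directly. For a general quadratic polynomial $q$ with $q(1)=2$, take the curve
\[uv=x-1,\qquad u^{10}+v^{10}=(x-1)^5\,(x\,q(x)^2-2).\]
The components of $\Omega$ span the same space as $u\vartheta$ and $v\vartheta$, where $\vartheta=dx/\sqrt{x(xq(x)^2-4)}$, and $D$ is the fiber over $x=1$. This description is not used below.
\end{rem}

\section{Proof of Theorem~\ref{T:main}}

By Proposition~\ref{P:existence}, some irreducible component of $\cS$ gives a family of pointed curves of dimension at least two. By Lemma~\ref{L:zeros}, the corresponding surfaces $(X,\omega)$, with all their scalar multiples, form an irreducible constructible subset of $\cH(2,1,1,1,1)$ or $\cH(2,2,2,2)$. Its dimension is at least three. Let $\M$ be its closure in the stratum. We write $\M_{\mathrm{dec}}$ or $\M_{\mathrm{ico}}$ for $\M$ according to the case.

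\begin{proof}[Proof of (1) and (2)]
By Lemma~\ref{L:periods}, locally on $\cS$ the periods lie in the fixed three-dimensional space $T\otimes\C$. So $\M$ has dimension exactly three, and it contains a nonempty open subset of $T\otimes\C$. By Lemma~\ref{L:linear} it is an orbit closure. Lemma~\ref{L:periods} gives its rank and its rel deformations, and shows that its field of definition is contained in $\Q(\sqrt5)$. The line $T\cap\ker p$ is not defined over $\Q$, so the field is $\Q(\sqrt5)$.
\end{proof}

For the remaining parts, let $\sigma$ be the nontrivial automorphism of $\Q(\sqrt5)$. The planes $p(T)$ and $p(T)^\sigma$ pull back to the isotypic components of $V$ and $V^\sigma$ in $H^1(Z;\R)$. These two representations are not isomorphic, because the trace of $h$ is irrational. So the two planes are linearly independent and orthogonal for the intersection form.

\begin{proof}[Proof of (3)]
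Suppose that a surface $(X,\omega)$ given by a special cover is a translation cover of a surface $(X',\omega')$ of lower genus. The plane $p(T)$ is spanned by the real and imaginary parts of $\omega$ and is not defined over $\Q$. Hence $X'$ is not a torus.

In the decagonal case $X'$ has genus two, and the cover either is unramified of degree three or has degree two. In the first case the number of double zeros of $\omega$ would be divisible by three. In the second the deck involution would fix the unique double zero, but a form invariant under an involution has odd order at each fixed point. Both cases are impossible.

In the icosahedral case every cone angle of $X$ at a zero is $6\pi$. As three is prime, the cover is unramified over the zeros of $\omega'$. So two distinct zeros of $\omega$ have the same image. The period of a path between them is an absolute period of $\omega'$, and therefore lies in the $\Q$-span of the absolute periods of $\omega$. The four velocities in (2) are distinct, so this happens only on a countable union of hyperplanes in $T\otimes\C$.
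\end{proof}

\begin{proof}[Proof of (4)]
The central element $-I\in G$ induces an involution of $X$ that negates $\omega$. Its fixed points correspond to the cycles of the local monodromies that contain a pair of opposite vertices. In the decagonal case there is one for each of the two edge reflections, and in the icosahedral case there are none. The quotient has genus two or three respectively. So in both cases the Prym variety is an abelian surface.

The anti-invariant part of $H^1(X;\R)$ is therefore $p(T)\oplus p(T)^\sigma$, an orthogonal sum of real Hodge structures. Let $\lambda\in\Q(\sqrt5)$ act by $\lambda$ on the first summand and by $\sigma(\lambda)$ on the second. This action is rational and self-adjoint, and it preserves the Hodge structure. So it is real multiplication on the Prym variety, with eigenform $\omega$.

Near $(X,\omega)$, the Prym eigenform locus of the stratum consists of the anti-invariant classes that project to $p(T)\otimes\C$; see~\cite{Mc2}. The involution exchanges two pairs of zeros, so this space has dimension four. It contains $T\otimes\C$ as a hyperplane.
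\end{proof}

\begin{thebibliography}{EMMW}

\bibitem[ACV]{ACV} D. Abramovich, A. Corti and A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003).

\bibitem[Ap]{Ap} P. Apisa, \emph{Periodic points in genus two: holomorphic sections over Hilbert modular varieties, Teichm\"uller dynamics, and billiards}, preprint (2017).

\bibitem[Ca]{Ca} K. Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{Limit linear series: basic theory}, Invent. Math. \textbf{85} (1986).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

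\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, \emph{Billiards, quadrilaterals, and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[La]{La} Y. H. J. Lam, \emph{Invariant subvarieties, reflection groups, and non-abelian Hodge theory}, arXiv:2612.23333.

\bibitem[Mc1]{Mc1} C. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Mc2]{Mc2} C. McMullen, \emph{Prym varieties and Teichm\"uller curves}, Duke Math. J. \textbf{133} (2006).

\bibitem[Mc3]{Mc3} C. McMullen, \emph{Dynamics of $\mathrm{SL}_2(\R)$ over moduli space in genus two}, Ann. of Math. \textbf{165} (2007).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. \textbf{185} (2017).

\bibitem[Wr]{Wr} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

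\bibitem[Yg]{Yg} F. Ygouf, \emph{Non arithmetic affine invariant orbifolds in $\cH^{odd}(2,2)$ and $\cH(3,1)$}, arXiv:2002.02004.

\end{thebibliography}

\end{document}
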